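\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Adaptive Sampling in Polylogarithmic Depth: $k$-means++, Randomly Pivoted Cholesky, and Exact Determinantal Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Adaptive sampling selects $k$ out of $n$ items, each with probability proportional to the error that the earlier selections leave on it. This loop is the $k$-means++ seeding, the randomly pivoted Cholesky factorization, and the standard sampler for determinantal point processes (DPPs). It is commonly regarded as sequential. The exact implementations known to us have depth $\Omega(k)$ in the first two cases and about $\sqrt k$ in the third.

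We show that all three can be run in parallel without any change to the output distribution. With high probability,
i) $k$-means++ on points in $\R^d$ with spread $\Delta$ takes depth $\O(\log(nd)\log(n\Delta))$ and the sequential work $\O(nkd)$,
ii) randomly pivoted Cholesky up to relative trace error $\eta$ takes depth $\O(\log^4 n\,\log(n/\eta))$ and work $\O(nk^2+k^3\log n)$, and
iii) an exact sample of a symmetric or nonsymmetric DPP takes $\O(\log n)$ rounds of determinant evaluations.
The proofs adapt the union bound over index sequences that Gudmundsson and Seybold used for the depth of geometric search DAGs.
\end{abstract}

\section{Introduction}
Adaptive sampling is a basic way to summarize a large data set by a few of its members. Each item has a weight that measures how badly the current summary represents it. One item is drawn with probability proportional to its weight, it joins the summary, and all weights are updated.

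The best known instance is $k$-means++~\cite{AV07}, where the weight of a point is its squared distance to the nearest chosen center. The expected clustering cost is within a factor $5(\ln k+2)$ of the optimum~\cite{MRS20}. If the weight of a vector is its squared distance to the \emph{span} of the chosen vectors, one obtains adaptive column selection~\cite{DV06}. On a Gram matrix this is the randomly pivoted Cholesky factorization~\cite{CETW25}. If the matrix is an orthogonal projection, the set of pivots is an exact sample of the DPP with that kernel~\cite{HKPV06}.

Much less is known about the parallel complexity of the loop than about the quality of its output. Every draw can change every weight, and the apparently sequential nature of $k$-means++ was the reason for replacing it with $k$-means$\|$~\cite{BMVKV12}. Gaussian elimination with the usual deterministic pivot rules is P-complete~\cite{Vav89}. This paper asks whether the random loop itself, with its exact distribution, can be executed in polylogarithmic depth.

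\subsection{Related Work}
Bahmani et al.~\cite{BMVKV12} oversample in a few passes and then recluster the sample. This changes the distribution. Makarychev, Reddy and Shan~\cite{MRS20} keep the distribution by viewing $k$-means++ as a race of exponential clocks. With batches of about $k$ candidates, their number of passes is logarithmic in the ratio of the optimal costs for one and for $k$ centers. Epperly, Tropp and Webber~\cite{ETW24} keep the distribution of randomly pivoted Cholesky by applying rejection sampling to blocks of proposals. These two works are the closest to ours, and we use their idea of a batch. Both decide the candidates of a batch one after another, so the depth remains $\Omega(k)$.

For DPPs, parallel counting is classical, and Anari, Hu, Saberi and Schild~\cite{AHSS21} asked for parallel sampling. Anari, Burgess, Tian and Vuong~\cite{ABTV23} sample symmetric DPPs exactly in depth $\tilde\O(\sqrt k)$. Polylogarithmic depth was reached in~\cite{AHLVXY23}, and with polynomial work for nonsymmetric DPPs in~\cite{ACV24}. These two algorithms discretize continuous diffusions and have an error in total variation. For arbitrary distributions with a counting oracle, $\tilde\O(n^{2/3})$ rounds suffice~\cite{AGR24}, later improved to $\tilde\O(\sqrt n)$~\cite{Auto25}.

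We decide a batch by fixed-point iteration with frozen randomness. This device is known from autoregressive models~\cite{SMLE21} and from single-site Markov chains under a Dobrushin-type condition~\cite{LY22}. Guessing and verifying coordinates in random order is due to~\cite{AGR24}. Our treatment of $k$-means++ also borrows from the analysis of the random greedy independent set by Blelloch, Fineman and Shun~\cite{BFS12}, where degrees fall as the random order advances.

\begin{table}[t]\centering
\begin{tabular}{|l|l|l|l|}\hline
Process & Reference & Depth & Distribution\\\hline
$k$-means++ & \cite{AV07,MRS20} & $\Omega(k)$ & exact\\
 & Corollary~\ref{cor:kmeans} & $\O(\log(nd)\log(n\Delta))$ & exact\\\hline
Pivoted Cholesky & \cite{CETW25,ETW24} & $\Omega(k)$ & exact\\
 & Corollary~\ref{cor:chol} & $\O(\log^4n\,\log(n/\eta))$ & exact\\\hline
DPP & \cite{ABTV23} & $\tilde\O(\sqrt k)$ & exact if symmetric\\
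 & \cite{AHLVXY23,ACV24} & polylogarithmic & approximate\\
 & Corollary~\ref{cor:dpp} & $\O(\log^3 n)$ & exact\\\hline
\end{tabular}
\caption{Parallel depth for selecting $k$ out of $n$ items. Here $\Delta$ is the spread of the points and $\eta$ is the relative trace error at which the factorization stops.}\label{tab}
\end{table}

\subsection{Contribution}
Our starting point is the depth analysis of Gudmundsson and Seybold~\cite[Section~4]{GS22} for randomized incremental constructions. They describe a path of the search DAG by an increasing sequence of indices, require one \emph{Pairwise Event} for each two consecutive indices, and bound the probability of the sequence by a product. The sum of these products over all sequences of length $\ell$ gains a factor $1/\ell!$. (Related path counts appear in~\cite{BFS12,BGSS20}.) We use this argument but none of their theorems.

Adaptive sampling has no sparse dependency DAG, since the distance to a span depends on all earlier choices. In Section~\ref{sec:events} we therefore attach the events to \emph{corrections}: the event for $i<j$ says that revising decision $i$ overturns decision $j$.

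Section~\ref{sec:depth} equips the loop with a clock $t$ and shows that the influence of a single item is $\O(\log n)/t$. This takes the place of the harmonic probabilities in~\cite{GS22}. The outcome is polylogarithmic depth for $k$-means++ whenever the spread is at most quasi-polynomial, and for randomly pivoted Cholesky whenever $1/\eta$ is (see Table~\ref{tab}). To our knowledge, no depth sublinear in $k$ was known for either process.

In Section~\ref{sec:further} we obtain exact samples in $\O(\log n)$ rounds of counting for every distribution of bounded total influence, which includes the DPPs. We also show that some dependence on the numerical range is necessary for general cost functions. Whether it is necessary for Euclidean distances, or for Cholesky, remains open.

\section{Recap: Adaptive Sampling}\label{sec:recap}
We use a CRCW PRAM with exact real arithmetic, including square roots and rounding, and with uniform random numbers in $[0,1)$. Fix a constant $\beta\ge1$. An event holds \emph{w.h.p.} if it has probability $1-\O(n^{-\beta})$, and hidden constants may depend on $\beta$. Only the resource bounds of our algorithms can fail. Their output distribution is always exact.

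Every item $x\in[n]$ and set $S\subseteq[n]$ have a \emph{weight} $w(x,S)\ge0$. It is zero for $x\in S$ and does not increase when $S$ grows. Write $w(B,S)=\sum_{x\in B}w(x,S)$ and $\Phi(S)=w([n],S)$, and assume $\Phi(\emptyset)>0$. Starting from $S=\emptyset$, the loop repeatedly adds an item $x$ with probability $w(x,S)/\Phi(S)$. It stops once $|S|=k$ or $\Phi(S)\le\eta\,\Phi(\emptyset)$, for given $k\le n$ and $\eta\in[0,1)$. The output is the ordered sequence of added items.

Let $\Psi\ge1$ be a number such that $\Phi(S)\ge\Phi(\emptyset)/\Psi$ whenever the loop does not stop at $S$. For $\eta>0$ we may take $\Psi=1/\eta$. The algorithm need not know $\Psi$. We consider two kinds of weights.

\emph{Nearest-center weights} are given by nonnegative numbers $w_0(x)$ and $c(x,y)$ with $c(x,x)=0$, through
\[
w(x,S)=\min\bigl(\{w_0(x)\}\cup\{c(x,y):y\in S\}\bigr).
\]
Neither symmetry nor a triangle inequality is assumed. For $k$-means++, one draws the first center $y_0$ uniformly, sets $c(x,y)=\|x-y\|^2$ and $w_0(x)=c(x,y_0)$, and runs $k-1$ steps with $\eta=0$. The \emph{spread} $\Delta$ is the ratio of the largest to the smallest nonzero distance, so $\Psi=n\Delta^2$ is admissible.

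\emph{Projection weights} are given by a positive semidefinite $n\times n$ matrix $K$. For the analysis, write $K$ as the Gram matrix of $v_1,\ldots,v_n\in\R^n$. Let $P_S$ be the projection onto the orthogonal complement of $\{v_y:y\in S\}$, and put
\[
w(x,S)=\|P_Sv_x\|^2,\qquad M_S=\sum_x (P_Sv_x)(P_Sv_x)^{\top}=P_SM_\emptyset P_S .
\]
Then $\Phi(S)=\tr M_S$. The Gram matrix $K^S$ of the vectors $P_Sv_x$ is the residual of the Cholesky factorization with pivots $S$, so the loop is randomly pivoted Cholesky. If $w(x,S)>0$, let $u_x$ be the unit vector along $P_Sv_x$. We have
\begin{equation}\label{eq:proj}
M_{S\cup\{x\}}=(I-u_xu_x^{\top})M_S(I-u_xu_x^{\top}),\qquad \sum_x w(x,S)\,u_xu_x^{\top}=M_S .
\end{equation}
If $w(x,S)=0$, adding $x$ changes no projection weight.

We will use Ville's inequality: a nonnegative supermartingale with initial value $z_0$ ever reaches the value $z$ with probability at most $z_0/z$.

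\section{Counting rounds using Pairwise Events}\label{sec:events}
Let $\omega_1,\ldots,\omega_m$ be random variables. For each $j$, let $F_j:\{0,1\}^{j-1}\to\{0,1\}$ be a function that is determined by $\omega_1,\ldots,\omega_j$. The system
\begin{equation}\label{eq:system}
a_j=F_j(a_1,\ldots,a_{j-1}),\qquad j=1,\ldots,m,
\end{equation}
has exactly one solution, as one sees by solving from left to right.

The \emph{parallel iteration} starts with $a^0=(0,\ldots,0)$. Round $r\ge1$ computes
\[
a^r_j=F_j(a^{r-1}_1,\ldots,a^{r-1}_{j-1})
\]
for all $j$ at once. It halts as soon as $a^r=a^{r-1}$, and then $a^r$ solves (\ref{eq:system}). The first $r$ bits are final after round $r$, so there are at most $m+1$ rounds. Note that $a^r_j$ is determined by $\omega_1,\ldots,\omega_j$.

To locate the cause of a change, we pass from $a^{r-1}$ to $a^r$ one bit at a time. For $r\ge1$ and $0\le i<j$, define
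\[
h^r_{i,j}=(a^r_1,\ldots,a^r_i,\;a^{r-1}_{i+1},\ldots,a^{r-1}_{j-1}).
\]
For $1\le i<j$, the \emph{Pairwise Event} $X^r_{i,j}$ is the event that $F_j(h^r_{i-1,j})\ne F_j(h^r_{i,j})$. The two arguments differ at most in bit $i$, and both are determined by $\omega_1,\ldots,\omega_{j-1}$. We call an index sequence $b_0<b_1<\dots<b_\ell$ \emph{feasible} if $X^r_{b_{r-1},b_r}$ occurs for every $r=1,\ldots,\ell$.

\begin{lemma}\label{lem:chain}
If $a^{\ell+1}\neq a^\ell$, then some sequence $b_0<\dots<b_\ell$ is feasible.
\end{lemma}
\begin{proof}
Suppose $a^{r+1}_j\ne a^r_j$ with $r\ge1$. These two bits are $F_j(h^r_{j-1,j})$ and $F_j(h^r_{0,j})$. Hence $X^r_{i,j}$ occurs for some $i<j$. This requires $h^r_{i-1,j}\neq h^r_{i,j}$, that is, $a^r_i\ne a^{r-1}_i$. Start with a bit $b_\ell$ in which $a^{\ell+1}$ and $a^\ell$ differ, and apply this step for $r=\ell,\ldots,1$.
\end{proof}

\subsection{How likely are long chains of corrections?}
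Following the terminology of~\cite{GS22}, we call the events \emph{roughly independent} with bounds $q_2,\ldots,q_m$ if every fixed sequence $b_0<\dots<b_\ell$ is feasible with probability at most $\prod_{r=1}^\ell q_{b_r}$. Here is a sufficient condition.

\begin{lemma}\label{lem:forward}
If $\Pr[X^r_{i,j}\mid\omega_1,\ldots,\omega_{j-1}]\le q_j$ holds almost surely for all $r$ and $i<j$, then the events are roughly independent with these bounds.
\end{lemma}
\begin{proof}
The first $\ell-1$ events of a sequence are determined by $\omega_1,\ldots,\omega_{b_{\ell-1}}$. Conditioning on all variables of index less than $b_\ell$ splits off the factor $q_{b_\ell}$. Induction on $\ell$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:rounds}
Let the events be roughly independent and let $Q\ge\sum_{j\geq 2}q_j$. For every positive integer $\ell\ge e^2Q$, the parallel iteration takes more than $\ell+1$ rounds with probability at most $me^{-\ell}$.
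\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:chain} and sum over all sequences. There are at most $m$ choices of $b_0$. Each product $q_{b_1}\cdots q_{b_\ell}$ with distinct indices appears $\ell!$ times in the expansion of $(\sum_j q_j)^\ell$. The probability is therefore at most
\[
m\sum_{2\le b_1<\dots<b_\ell}q_{b_1}\cdots q_{b_\ell}\;\le\; m\,\frac{Q^\ell}{\ell!}\;\le\; m\Bigl(\frac{eQ}{\ell}\Bigr)^{\ell}\;\le\; me^{-\ell}.\qedhere
\]
\end{proof}

\section{Adaptive Sampling has w.h.p. small depth}\label{sec:depth}
We assume $k\ge\ln n$. For smaller $k$, the plain loop already meets the bounds of Corollaries~\ref{cor:kmeans} and~\ref{cor:chol}.

The algorithm keeps the set $S$ and a clock $t$, initially $\emptyset$ and $0$. It repeats the following \emph{phase}.
\begin{enumerate}
\item Put $\tau=1/\Phi(S)$ and $m=\lfloor t\,\Phi(S)\rfloor+1$.
\item Draw $m$ independent \emph{tickets} $\omega_j=(x_j,\rho_j)$. The item $x_j$ equals $x$ with probability $\tau w(x,S)$, and $\rho_j$ is uniform in $[0,w(x_j,S))$.
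\item Solve (\ref{eq:system}) by the parallel iteration, where
\[
F_j(a_1,\ldots,a_{j-1})=1\iff \rho_j<w\bigl(x_j,\;S\cup\{x_i:i<j,\ a_i=1\}\bigr).
\]
Ticket $j$ is \emph{accepted} if $a_j=1$ in the solution.
\item Append the accepted items to $S$ in order, and add $m\tau$ to $t$. If some prefix of the sequence satisfies the stopping rule, output the shortest such prefix and halt.
\end{enumerate}

For the analysis, imagine that the tickets are processed one at a time and that each advances the clock by the $\tau$ of its phase. Let $S$ be the set just before a ticket. Weights have not increased since the start of the phase. So, conditioned on all earlier tickets,
\begin{equation}\label{eq:step}
\Pr[\text{the ticket is accepted and its item is }x]=\tau\,w(x,S).
\end{equation}
Whichever ticket is the next to be accepted, its item thus has distribution $w(\cdot,S)/\Phi(S)$. The first ticket of a phase is always accepted. Hence the algorithm halts after at most $k$ phases, and its output has exactly the distribution of the loop.

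\begin{lemma}\label{lem:phases}
W.h.p.\ there are $\O(\log(k\Psi))$ phases and $\O(k)$ tickets in total.
\end{lemma}
\begin{proof}
By (\ref{eq:step}), a ticket is accepted with conditional probability $p=\tau\Phi(S)$. Let $Y$ be the sum of these probabilities over the tickets processed so far. Since $(1-p/2)e^{p/2}\le1$, the process $2^{-|S|}e^{Y/2}$ is a supermartingale with initial value $1$. By Ville's inequality, w.h.p.\ we have $Y\le2|S|\ln2+2\beta\ln n$ at all times. In that case $Y\le Y^*:=(2+2\beta)k$ at the start of every phase.

Let $t_i,\Phi_i,Y_i$ be the values at the start of phase $i$. Since $m\tau>t$, we have $t_{i+1}>2t_i$. Also $t_2=1/\Phi(\emptyset)$. As $\Phi$ never increases, every phase $i\ge2$ that is started satisfies
\[
2^{i-2}/\Psi\;\le\; t_i\Phi_i\;\le\;2(t_i-t_{i-1})\Phi_i\;\le\;2(Y_i-Y_{i-1}).
\]
The outer terms give $i=\O(\log(\Psi Y^*))$. Phase $i$ has at most $1+t_i\Phi_i$ tickets, so the total is at most $k+2Y^*$.
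\end{proof}

\subsection{How much can one ticket change?}
We measure the influence of a single item by a number $\lambda(S)$. For nearest-center weights, let
\[
B_x(S)=\{y:c(x,y)<w(x,S)\},\qquad \lambda(S)=\max_x\, w(B_x(S),S).
\]
Thus $B_x(S)$ holds the items whose selection would lower the weight of $x$. For projection weights, let $\lambda(S)=\|M_S\|$ be the largest eigenvalue of $M_S$.

\begin{lemma}\label{lem:rough}
Condition on the history before a phase that starts with the set $S$. The Pairwise Events of this phase are roughly independent with $q_j=\tau\lambda(S)$.
\end{lemma}
\begin{proof}
For nearest-center weights we expose a sequence backwards. Here $F_j=0$ exactly if some $i<j$ has $a_i=1$ and $c(x_j,x_i)\le\rho_j$. So $X^r_{i,j}$ implies $c(x_j,x_i)\le\rho_j<w(x_j,S)$, and therefore $x_i\in B_{x_j}(S)$. Reveal the independent items $x_{b_\ell},x_{b_{\ell-1}},\ldots,x_{b_0}$ in this order. Each item after the first has to fall into a set that is already known. That set has probability at most $\tau\lambda(S)$.

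For projection weights we use Lemma~\ref{lem:forward}. Fix the tickets before $j$. The vectors $h^r_{i-1,j}$ and $h^r_{i,j}$ then correspond to two known supersets of $S$. These are either equal, or they are $T$ and $T\cup\{x_i\}$ in some order. In the latter case, $X^r_{i,j}$ occurs exactly if
\[
w(x_j,T\cup\{x_i\})\le\rho_j<w(x_j,T).
\]
This has probability $\tau\bigl(\Phi(T)-\Phi(T\cup\{x_i\})\bigr)$. By (\ref{eq:proj}), the difference is zero or equals $u^{\top}M_Tu$ for a unit vector $u$. Finally $M_T=P_TM_SP_T$ gives $\|M_T\|\le\|M_S\|$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $\Lambda=(\beta+2)\ln n$. W.h.p.\ we have $t\,\lambda(S)\le\Lambda$ at the start of every phase.
\end{lemma}
\begin{proof}
\emph{Nearest-center weights.} Fix $B\subseteq[n]$. Let $Z=\exp(t\,w(B,S))$ while $S\cap B=\emptyset$, and $Z=0$ afterwards. Suppose $Z>0$ and put $W=w(B,S)$. By (\ref{eq:step}), the next ticket sets $Z$ to zero with probability $\tau W$. Otherwise the weight of $B$ does not increase. The expected next value is thus at most
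\[
(1-\tau W)\,e^{(t+\tau)W}\le e^{tW}.
\]
So $Z$ is a supermartingale with initial value $1$, and it reaches $e^\Lambda$ with probability at most $n^{-\beta-2}$. Take a union bound over the at most $n^2$ sets $\{y:c(x,y)\le c(x,y')\}$ with $x,y'\in[n]$. Every nonempty $B_x(S)$ is one of them, and it is disjoint from $S$. The claim follows.

\emph{Projection weights.} Let $M$ be symmetric, $u$ a unit vector, and $M'=(I-uu^{\top})M(I-uu^{\top})$. For every convex $f$ with $f(0)=0$,
\begin{equation}\label{eq:jensen}
\tr f(M')\le\tr f(M)-u^{\top}f(M)u .
\end{equation}
To see this, note that $M'u=0$, and extend $u$ by vectors $e_2,\ldots,e_n$ to an orthonormal eigenbasis of $M'$. The eigenvalue of $e_i$ is $e_i^{\top}Me_i$. Jensen's inequality gives $f(e_i^{\top}Me_i)\le e_i^{\top}f(M)e_i$, and summing over $i$ yields (\ref{eq:jensen}).

Now consider $Z=\tr\exp(tM_S)-|S|$. Let $M$ and $M'$ be the matrices $M_S$ before and after a ticket. We apply (\ref{eq:jensen}) with $f(z)=e^{(t+\tau)z}-1$. Together with (\ref{eq:step}) and (\ref{eq:proj}), this gives
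\begin{align*}
\E\bigl[\tr e^{(t+\tau)M'}\bigr]
&\le\tr e^{(t+\tau)M}-\tau\sum_xw(x,S)\,u_x^{\top}f(M)u_x\\
&=\tr e^{(t+\tau)M}-\tau\tr\bigl(Mf(M)\bigr)\\
&=\tr\bigl((I-\tau M)\,e^{(t+\tau)M}\bigr)+\tau\tr M\\
&\le\tr e^{tM}+\tau\Phi(S).
\end{align*}
The last step applies $(1-\tau z)e^{\tau z}\le1$ to each eigenvalue. The expected increase of $|S|$ is also $\tau\Phi(S)$. Hence $Z$ is a supermartingale, with initial value $n$.

An accepted item has positive weight when it is added. So the vectors $v_y$ with $y\in S$ are linearly independent, and $M_S$ has at least $|S|$ zero eigenvalues. It follows that $Z\ge0$ always, and that $Z\ge e^{t\lambda(S)}$ whenever $M_S\ne0$. By Ville's inequality, $Z$ reaches $e^\Lambda$ with probability at most $n^{-\beta-1}$.
\end{proof}

Combining these lemmas gives the main result.

\begin{theorem}\label{thm:main}
For nearest-center weights and for projection weights, the algorithm has exactly the output distribution of adaptive sampling. W.h.p.\ it uses $\O(\log(k\Psi))$ phases, $\O(k)$ tickets in total, and $\O(\log n)$ rounds in each phase.
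\end{theorem}
\begin{proof}
Only the number of rounds is left to prove. Call the start of a phase \emph{good} if $t\lambda(S)\le\Lambda$ and $m\le k+2Y^*$. By Lemma~\ref{lem:decay} and the proof of Lemma~\ref{lem:phases}, w.h.p.\ all starts are good. Goodness is decided before the tickets of the phase are drawn. Given a good start, the bounds of Lemma~\ref{lem:rough} sum to
\[
(m-1)\,\tau\lambda(S)\le t\,\lambda(S)\le\Lambda .
\]
By Theorem~\ref{thm:rounds}, the phase then exceeds $\lceil e^2\Lambda\rceil+1$ rounds with probability $\O(n^{-\beta-1})$. There are at most $n$ phases.
\end{proof}

\subsection{Work and depth}
The tickets of a phase are drawn by a prefix sum over the weights and $m$ binary searches. This takes depth $\O(\log n)$ and work $\O(n+m\log n)$. It remains to implement the rounds and the update of the weights. In the update we discard accepted items beyond the $k$-th.

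\begin{corollary}\label{cor:kmeans}
The $k$-means++ seeding of $n$ points in $\R^d$ with spread $\Delta$ can be sampled exactly, w.h.p.\ in depth $\O(\log(nd)\log(n\Delta))$ and with work $\O(nkd)$.
\end{corollary}
\begin{proof}
For each ticket $j$, list the indices $i<j$ with $c(x_j,x_i)\le\rho_j$. This takes work $\O(m^2d)$ and depth $\O(\log(nd))$. Given a good start and ticket $j$, the length of its list is binomial with mean at most $\Lambda$. It reaches $\ell$ with probability at most $\Lambda^\ell/\ell!$, so w.h.p.\ all lists have length $\O(\log n)$. A round evaluates one NOR per list, in constant depth and with work $\O(m\log n)$.

Suppose the phase adds $s\ge1$ centers. Their distances to all points, followed by prefix minima and sums, give the weights and the value of $\Phi$ after each new center. This takes work $\O(nsd)$ and depth $\O(\log(nd))$. By Theorem~\ref{thm:main}, the total work is $\O(k^2d+k\log^2n+nkd)=\O(nkd)$.
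\end{proof}

In particular, the depth is $\O(\log^2n)$ if the coordinates are integers and both they and $d$ are polynomially bounded in $n$. Since the distribution is unchanged, every guarantee for $k$-means++ holds for the parallel algorithm as well.

For Cholesky we need a standard fact. The characteristic polynomial of an $m\times m$ matrix~\cite{Csa76,PS78}, and the value at that matrix of a polynomial of degree at most $m$~\cite{PS73}, can be computed in depth $\O(\log^2m)$ with $\O(\sqrt m)$ matrix products and $\O(m^3)$ further operations. With a matrix multiplication exponent below $5/2$~\cite{CW90}, the work is $\O(m^3)$.

The same bounds hold for a Schur complement $G_{JJ}-G_{JA}G_{AA}^{+}G_{AJ}$ of a positive semidefinite matrix $G$, even if $G_{AA}$ is singular. Indeed, write the characteristic polynomial of $G_{AA}$ as $z^\nu p(z)$ with $p(0)\neq0$. The polynomial $h(z)=(1-p(z)/p(0))/z$ equals $1/z$ at every nonzero eigenvalue. The columns of $G_{AJ}$ lie in the range of $G_{AA}$, so $h(G_{AA})$ can replace the pseudoinverse.

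\begin{corollary}\label{cor:chol}
Randomly pivoted Cholesky, stopped after $k$ pivots or at relative trace error $\eta>0$, can be executed with its exact distribution, w.h.p.\ in depth $\O(\log^4n\,\log(n/\eta))$ and with work $\O(nk^2+k^3\log n)$.
\end{corollary}
\begin{proof}
We maintain the partial factor $L$ with $K^S=K-LL^{\top}$. The matrix $G=(K^S_{x_ix_j})_{i,j\le m}$ of the tickets costs work $\O(m^2k)$.

A round needs, for every $j$, the squared distance of $P_Sv_{x_j}$ to the span of the vectors $P_Sv_{x_i}$ with $i<j$ and $a_i=1$. Split the tickets into a first half $I$ and a second half $J$, and let $A=\{i\in I:a_i=1\}$. Recurse in parallel on $G_{II}$ and on $G_{JJ}-G_{JA}G_{AA}^+G_{AJ}$. The latter is the Gram matrix of the second half after projecting out $A$. So the $1\times1$ matrices at the bottom of the recursion are the required values. A round takes depth $\O(\log^3m)$ and work $\O(m^3)$.

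Let $N$ be the $s$ new pivots of a phase. The matrix $K^S_{NN}$ is positive definite. The same halving, with a triangular inversion at each step, gives its Cholesky factorization $R^{\top}R$ within the bounds of one round. The new columns of $L$ are $K^S_{[n],N}R^{-1}$ and cost work $\O(nsk)$. Prefix sums of their squared entries give the weights and the trace after each new pivot. Summing over the phases with Theorem~\ref{thm:main} proves the claim.
\end{proof}

If $K$ is a projection of rank $k$, then $\Phi(S)=k-|S|$ throughout the loop. Choosing $\eta=1/(2k)$ therefore samples its DPP exactly, in polylogarithmic depth and within a logarithmic factor of the work $\O(nk^2)$ of the plain loop.

\section{Further Applications and Limits}\label{sec:further}

\subsection{Exact sampling in $\O(\log n)$ rounds of counting}
Let $\mu$ be a distribution on the subsets of $[n]$, with generating polynomial $g(z)=\sum_T\mu(T)\prod_{y\in T}z_y$. For $z\in\R^n_{>0}$, let $\mu_z(T)$ be proportional to $\mu(T)\prod_{y\in T}z_y$. We say that $\mu$ has \emph{total influence at most $\gamma$} if
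\begin{equation}\label{eq:influence}
\sum_{x\ne y}\bigl|\mu_z(x\in T\mid y\in T)-\mu_z(x\in T\mid y\notin T)\bigr|\le\gamma
\end{equation}
for all such $z$ and all $y$ for which both conditions have positive probability.

The parallel iteration may pass through partial assignments of probability zero, so we first extend conditional probabilities to them. Encode a partial assignment by $\sigma\in\{-1,0,1\}^n$, where the values mean \emph{out}, \emph{unassigned} and \emph{in}. For an unassigned $x$, put
\[
p_x(\sigma)=\lim_{\theta\to\infty}\mu_{\theta^\sigma}(x\in T),\qquad\text{where }\theta^\sigma=(\theta^{\sigma_1},\ldots,\theta^{\sigma_n}).
\]
The limit exists, because the expression is a bounded rational function of $\theta$. The exponent $\sum_{y\in T}\sigma_y$ is largest exactly for the sets $T$ that agree with $\sigma$. Hence $p_x(\sigma)$ is the usual conditional probability whenever $\sigma$ has positive probability.

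The value $1-p_x(\sigma)$ is the limit of $g(\theta^\sigma)|_{z_x=0}\,/\,g(\theta^\sigma)$. After multiplication by $\theta^n$, numerator and denominator are polynomials in $\theta$ of degree at most $2n$. So $p_x(\sigma)$ is obtained by interpolation from $\O(n)$ simultaneous evaluations of $g$.

\begin{theorem}\label{thm:counting}
If $\mu$ has total influence at most $\gamma$, then an exact sample of $\mu$ can be drawn w.h.p.\ in $\O((1+\gamma)\log n)$ rounds, each with $\O(n^2)$ evaluations of $g$.
\end{theorem}
\begin{proof}
Draw a uniform permutation $\pi$ of $[n]$ and independent uniform $U_1,\ldots,U_n\in[0,1)$, and let $\omega_j=(\pi(j),U_j)$. Given bits $a_1,\ldots,a_{j-1}$, let $\sigma$ assign $2a_i-1$ to $\pi(i)$ for $i<j$ and leave the other items unassigned. Define $F_j=1$ if and only if $U_j<p_{\pi(j)}(\sigma)$. Solving (\ref{eq:system}) from left to right is sampling by the chain rule. The parallel iteration finds the same solution, so $\{\pi(j):a_j=1\}$ has distribution $\mu$.

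Suppose $\sigma$ and $\sigma'$ differ only at an item $y$ that both assign. For each $\theta$, the measures $\mu_{\theta^\sigma}$ and $\mu_{\theta^{\sigma'}}$ are equal or are mixtures of the same two conditional measures in (\ref{eq:influence}). Letting $\theta\to\infty$ gives
\[
\sum_{x\text{ unassigned}}|p_x(\sigma)-p_x(\sigma')|\le\gamma .
\]
Now fix $\omega_1,\ldots,\omega_{j-1}$. The two assignments in the definition of $X^r_{i,j}$ are then known, and they differ at most at $\pi(i)$. The item $\pi(j)$ is uniform among the $n-j+1$ unassigned items, and the event needs $U_j$ to fall between its two probabilities. Thus
\[
\Pr[X^r_{i,j}\mid\omega_1,\ldots,\omega_{j-1}]\le\frac{\gamma}{n-j+1}.
\]
Lemma~\ref{lem:forward} and Theorem~\ref{thm:rounds} apply with $Q=\gamma(1+\ln n)$. Take $\ell=\lceil e^2Q+(\beta+1)\ln n\rceil$.
\end{proof}

The following criterion is a special case of a result of Alimohammadi, Anari, Shiragur and Vuong~\cite{AASV21}. We include their argument for completeness. Let $H$ be the open right half of the complex plane.

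\begin{lemma}\label{lem:stable}
If $g$ has no zero in $H^n$, then $\mu$ has total influence at most $1$.
\end{lemma}
\begin{proof}
Fix $z$ and $y$ as in (\ref{eq:influence}), and write $g=g_0+z_yg_1$. Neither $g_0$ nor $g_1$ is the zero polynomial. Letting $z_y$ tend to $0$ and to $\infty$, Hurwitz's theorem shows that neither has a zero in $H^{n-1}$. There $-g_0/g_1\notin H$, so $R=g_1/g_0$ has nonnegative real part. For signs $\varepsilon_x\in\{-1,1\}$, consider
\[
\varphi(\zeta)=R\bigl((z_x\zeta^{\varepsilon_x})_{x\neq y}\bigr)\big/R\bigl((z_x)_{x\ne y}\bigr),\qquad\zeta\in H .
\]
This function is holomorphic, has nonnegative real part, and satisfies $\varphi(1)=1$. It therefore maps $H$ to $H$, and the Schwarz lemma gives $|\varphi'(1)|\le1$. On the other hand,
\[
\varphi'(1)=\sum_{x\ne y}\varepsilon_x\bigl(\mu_z(x\in T\mid y\in T)-\mu_z(x\in T\mid y\notin T)\bigr).
\]
Choose the signs so that all terms are nonnegative.
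\end{proof}

A possibly nonsymmetric DPP has $\mu(T)\propto\det C_{TT}$ for a real matrix $C$ with $C+C^{\top}\succeq0$. Its generating polynomial is proportional to $\det(I+DC)$, where $D=\operatorname{diag}(z)$. For $z\in H^n$ the matrix $D^{-1}+C$ has a positive definite Hermitian part, so this determinant is nonzero.

A DPP with a symmetric marginal kernel $0\preceq K\preceq I$ has $g(z)=\det(I-K+DK)$. For $K\prec I$ it is of the previous form, with $C=K(I-K)^{-1}$. The general case follows from Hurwitz's theorem, since $g(1,\ldots,1)=1$. Lemma~\ref{lem:stable} thus covers both families. Determinants and interpolation have depth $\O(\log^2n)$~\cite{Csa76}, which yields the following.

\begin{corollary}\label{cor:dpp}
Symmetric and nonsymmetric DPPs on $n$ items can be sampled exactly with polynomial work, w.h.p.\ in $\O(\log n)$ rounds of determinant evaluations and in depth $\O(\log^3n)$. These bounds do not depend on the entries of the kernel.
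\end{corollary}

The generating polynomial of a strongly Rayleigh distribution has, by definition, no zero with all variables in the upper half-plane. If all sets in the support have the same size, the polynomial is homogeneous, and we may rotate that half-plane to $H$. So $\O(\log n)$ rounds of counting also suffice for every such distribution.

\subsection{The dependence on the numerical range}
Theorem~\ref{thm:main} holds for arbitrary costs $c$. In that generality, the dependence on $\Psi$ is unlikely to be removable.

\begin{observation}
Suppose adaptive sampling with arbitrary rational nearest-center weights can be simulated, up to total variation distance $1/20$, by uniform randomized Boolean circuits of polynomial size and polylogarithmic depth. Then every problem in P has such circuits with bounded error.
\end{observation}
\begin{proof}
Given a graph on $[n]$, put $w_0(x)=(4n)^{-x}$. Let $c(x,y)=0$ if $y$ is equal or adjacent to $x$, and $c(x,y)=w_0(x)$ otherwise. Run the loop with $k=n$ and $\eta=0$. Each step selects the smallest vertex of positive weight with probability at least $1-1/(4n)$. So with probability at least $3/4$ the output is the lexicographically first maximal independent set. Deciding membership in this set is P-complete~\cite{Cook85}.
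\end{proof}

\subsection*{Conclusion and Future Work}
Although every choice of adaptive sampling depends on the earlier ones, revising one choice overturns few of the later choices in its batch. Counting index sequences turns this into a logarithmic number of rounds. This gives exact parallel versions of $k$-means++, of randomly pivoted Cholesky, and of determinantal sampling.

Our bounds for the first two processes grow with $\log\Delta$ and $\log(1/\eta)$. The hard instances above are not metric, and we do not know whether these factors can be avoided for squared Euclidean distances or for projection weights. The Cholesky algorithm also assumes exact arithmetic, and a numerically stable version of it would be of interest.

\end{document}
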